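# Automorphism groups of smooth compact pseudoconvex hypersurfaces

Claude

*Autonomous unpublished manuscript*

## §0 Introduction

A real polynomial $P$ on $\mathbb C^n$ is called *balanced* if there are positive integers $m_1,\dots,m_n$ such that $P$ is a linear combination of monomials $z^\alpha\bar z^\beta$ with
$$\sum\alpha_k/m_k=\sum\beta_k/m_k=1.$$
If moreover $P(z)>0$ for $z\ne0$, the domain
$$\{(z,w)\in\mathbb C^n\times\mathbb C:\ |w|^2+P(z)<1\}\tag{0.1}$$
is called a *polynomial ellipsoid*. Its boundary is a compact real algebraic hypersurface in $\mathbb C^N$, $N=n+1$. Its automorphism group is noncompact, since every automorphism of the disc $\{z=0,\ |w|<1\}$ extends to (0.1).

The automorphism group of a bounded domain is noncompact exactly when some orbit accumulates at the boundary. Greene and Krantz [GK] conjectured that, for a bounded pseudoconvex domain with $C^\infty$ boundary, every such accumulation point is of finite type (see [Z1] for this formulation). The work of Bedford and Pinchuk suggests the stronger conjecture that the domain is biholomorphic to a polynomial ellipsoid (see [IK]).

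We prove both conjectures for pseudoconvex domains in every dimension (Theorem 1 and Corollary 1.1). Nothing is assumed about the type or the topology of the boundary, or about the regularity of the Bergman projection or of the automorphisms. In particular, the boundary is allowed to contain analytic discs, and the main part of the proof (Theorem 2) deals with these. Pseudoconvexity is used throughout, and we make no claim without it.

Our starting point is the work of Baouendi, Ebenfelt and Rothschild [BER]. They showed that the stability group of a real analytic hypersurface at a finitely nondegenerate point is a Lie group parametrized by jets, and they computed it in examples. This leads to the question of which hypersurfaces have large groups, and Theorem 1 answers its global form. Their method is to differentiate the mapping identity along CR vector fields and then to solve for the mapping by nondegeneracy. In §2 we differentiate the infinitesimal identity once, and a maximum principle takes the place of nondegeneracy.

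In §3 a divergent sequence of automorphisms yields a complete vector field, which may be multivalued. In §4 we show that this field is single-valued and has exactly one boundary zero, through which no analytic disc passes. Further automorphisms are produced in §5, and the domain is identified in §6.

The strongly pseudoconvex case is the theorem of Wong [W] and Rosay [R]. Bedford and Pinchuk treated real analytic boundaries in $\mathbb C^2$, pseudoconvex boundaries of finite type with Levi corank at most one, and convex boundaries of finite type [BP1]–[BP3]. The idea of obtaining a vector field by scaling and studying its boundary zero is theirs; see also Frankel [Fr]. Zimmer showed that a pseudoconvex domain of finite type with at least two orbit accumulation points has a weighted homogeneous polynomial model [Z2]. He also proved Theorem 1 for convex domains whose limit set meets two closed complex faces [Z1]. Other results cover Reinhardt domains [FIK], certain exponentially flat points in $\mathbb C^2$ [KK], and fixed points of smooth CR contractions [KY]. The preprint [Kr] addresses the Greene–Krantz conjecture for $N=2$.

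## §1 Main results and preliminary estimates

**Theorem 1.** *Let $\Omega\subset\mathbb C^N$, $N\ge2$, be a bounded pseudoconvex domain with $C^\infty$ boundary $M$. Then $\operatorname{Aut}(\Omega)$ is noncompact if and only if $\Omega$ is biholomorphic to a polynomial ellipsoid. The biholomorphism extends to a diffeomorphism of the closures.*

**Corollary 1.1.** *If an orbit of $\operatorname{Aut}(\Omega)$ accumulates at a point of $M$, then every point of $M$ is of finite type in the sense of D'Angelo.*

**Theorem 2.** *If $\operatorname{Aut}(\Omega)$ is noncompact, then $\Omega$ is simply connected and carries a complete holomorphic vector field, smooth on $\overline\Omega$, with exactly one zero $p\in\overline\Omega$. This zero lies on $M$ and has order two, and no nonconstant analytic disc in $M$ passes through it.*

We write $G=\operatorname{Aut}(\Omega)$, $G_0$ for its identity component and $\mathfrak g$ for its Lie algebra. By H. Cartan's theorems, $G$ acts properly, and a divergent sequence in $G$ has a subsequence converging to a holomorphic map $\Omega\to M$. Convergence of maps is locally uniform, and we pass to subsequences without comment.

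By [DF1] there are a smooth defining function $\rho$, positive on $\Omega$, and $\eta\in(0,1)$ such that $\rho^\eta$ is plurisuperharmonic. Hence $\Omega$ is taut: a limit of holomorphic maps from a connected manifold into $\Omega$ has its image in $\Omega$ or in $M$. We shall use the Cartan–Carathéodory theorem: a holomorphic self-map of a taut manifold whose Jacobian has modulus one at a fixed point is an automorphism.

Let $\mathbb H$ be the upper half-plane and let $u\ge0$ be superharmonic on $\mathbb H$. Comparison with harmonic measure, followed by scaling, gives an absolute constant $c>0$ such that
$$u\ge1\text{ on }[i,2i]\ \Longrightarrow\ u(s)\ge c\,\frac{\operatorname{Im}s}{1+|s|^2},\tag{1.2}$$
$$u(iy)\ge y\text{ for all large }y\ \Longrightarrow\ u(s)\ge c\operatorname{Im}s.\tag{1.3}$$

Put $\theta=2i\partial\rho$, so that $d\rho=\operatorname{Im}\theta$, and $L(v,v')=\sum\rho_{j\bar k}v_j\bar v'_k$. For $x\in M$ let $\nu_x$ be the vector orthogonal to $\ker\theta_x$ with $\theta_x(\nu_x)=1$. The points
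$$x_y=x+iy\nu_x,\qquad y>0,$$
form the inner normal. *Adapted coordinates* at $x$ are affine coordinates $Z=(z,w)$ centered at $x$ with $\theta_x=dw$ and $\nu_x=\partial_w$. Uniformly in $x$ and small $y$, the domain contains the tangent disc $\{z=0,\ |w-ic|<c\}$ and the set
$$\{|z|<c\sqrt y,\ |w-iy|<y/2\}.\tag{1.4}$$
Accordingly we put $\|v\|_y=|v_z|/\sqrt y+|v_w|/y$.

The first estimate below is a form of Fu's estimate for the Kobayashi metric [Fu].

**Lemma 1.5.** *Let $f$ be a holomorphic map from the unit ball $\mathbb B\subset\mathbb C^N$ into $\Omega$, and $v=\rho\circ f$. Then $|dv(0)|\le Cv(0)^{2/3}$, and $v\le Cv(0)^\beta$ on $\frac12\mathbb B$. The constants $C,\beta>0$ depend only on $\Omega$.*

*Proof.* We may assume $v(0)$ small. The derivatives of $v$ are uniformly bounded on $\frac34\mathbb B$, and the mean of $v^\eta$ over any ball centered at $0$ is at most $v(0)^\eta$. On the ball of radius $r=v(0)^{1/3}$, $v$ differs from its second order Taylor polynomial by $O(v(0))$. All quasi-norms on polynomials of degree at most two are equivalent, so $r|dv(0)|\lesssim v(0)$. If $m$ is the maximum of $v$ on $\frac12\overline{\mathbb B}$, then $v\ge m/2$ on a ball of radius $cm$. Hence $m^{\eta+2N}\lesssim v(0)^\eta$. $\square$

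Consider local holomorphic coordinates at a point of $M$ in which $\Omega$ is given by
$$\rho_0=\operatorname{Im}w-r(z,u)>0,\qquad u=\operatorname{Re}w,\quad r(0)=0,\quad dr(0)=0.$$
Put $\nu=\partial_w$ and $\chi=\arctan r_u$. If $\mu>|r_{uu}(0)|$, then for $q$ near $0$ and small $\sigma\in\mathbb C$,
$$\Big|\rho_0(q+\sigma\nu)-\rho_0(q)-\frac{\operatorname{Im}(\sigma e^{-i\chi(q)})}{\cos\chi(q)}\Big|\le\mu|\sigma|^2.\tag{1.6}$$

**Lemma 1.7.** *Let $K$ be a compact subset of a simply connected pseudoconvex domain $D\subset\mathbb C^m$. There are a compact set $K'\subset D$ and a constant $C$ with the following property. Given $\mu>|r_{uu}(0)|$, let $f:D\to\overline\Omega$ be holomorphic, with $f(K')$ sufficiently close to $0$ and $\rho_0\circ f\le d$ on $K'$, where $d>0$ is sufficiently small. Then there is a holomorphic function $H$ near $K$ with*
$$|\operatorname{Im}H-\chi\circ f|\le C\sqrt{\mu d}\quad\text{on }K.$$

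*Proof.* Choose domains $K\subset D_1\Subset D_2\Subset D_3\Subset D_4\Subset D$ such that $D_2$ is pseudoconvex and every loop in $D_1$ is contractible in $D_2$. Put $K'=\overline D_4$, $h=\chi\circ f$ and $\varepsilon=\sqrt{\mu d}$.

Let $\Delta$ be a closed affine disc in $D_3$. Let $F$ be holomorphic inside $\Delta$, with $\operatorname{Im}F=h$ on $\partial\Delta$ and $\operatorname{Re}F=0$ at the center. Since $h$ is small in $C^1(D_3)$, we have $|F|\le\frac12$. Consider the discs
$$f+(te^F+4id)\nu,\qquad t\in\mathbb R,\ |t|\le\sqrt{d/\mu}.$$
By (1.6) their boundaries lie in $\Omega$, and so does the whole disc with $t=0$. By the continuity principle they all lie in $\Omega$. Applying (1.6) at interior points with $t=\pm\sqrt{d/\mu}$ gives $|\operatorname{Im}F-h|\lesssim\varepsilon$ on $\Delta$.

Thus $h$ is within $O(\varepsilon)$ of a harmonic function on every affine disc in $D_3$. Let $h'$ be its convolution with a fixed radial mollifier of small support. Integrating along complex lines, we find that on $D_2$ we have $h'-h=O(\varepsilon)$, and $\partial\bar\partial h'=O(\varepsilon)$ in every $C^k$ norm. Since $D_2$ is Stein, $i\partial\bar\partial$ maps $C^\infty(D_2,\mathbb R)$ onto the closed subspace of exact real $(1,1)$-forms. By the open mapping theorem, $h'$ is within $O(\varepsilon)$ on $D_1$ of a function pluriharmonic on $D_2$. That function has a conjugate on $D_1$. $\square$

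The case $d=0$ is a known property of complex submanifolds of $M$; see [BF], [BS].

**Corollary 1.8.** *Let $\gamma$ be a holomorphic map into $M$. Locally there is a smooth real function $\kappa$, unique up to an additive constant, such that $e^{-\kappa}\theta_\gamma$ is holomorphic. If $\gamma$ depends on one variable $s$, then*
$$\partial\kappa/\partial(\operatorname{Im}s)=4\operatorname{Re}L(\gamma',\nu_\gamma).\tag{1.9}$$

*Proof.* The image of $d\gamma$ consists of null vectors of the Levi form, which by pseudoconvexity lie in its kernel. Hence $\bar\partial\theta_\gamma$ is a multiple of $\theta_\gamma$, and $\theta_\gamma/\theta_\gamma(\nu)$ is holomorphic. The argument of $\theta_\gamma(\nu)$ is $-\chi\circ\gamma$, which is pluriharmonic by Lemma 1.7. This gives $\kappa$. Uniqueness holds because a positive holomorphic function is constant. Finally, evaluating $2iL(\cdot,\gamma')=\kappa_{\bar s}\,\theta_\gamma$ on $\nu_\gamma$ gives (1.9). $\square$

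If $\gamma$ is defined on a simply connected plane domain, then $\kappa$ exists globally. There is then a holomorphic $\mathbb C^N$-valued function $V$ with $\theta_\gamma(V)=e^\kappa$, whose value at one point may be prescribed subject to this equation.

## §2 Boundary behavior of complete vector fields

Let $\widetilde\Omega\to\Omega$ be the covering with deck group $H_1(\Omega,\mathbb Z)/\text{torsion}\cong\mathbb Z^l$. It is Stein and taut, and it extends to a covering of $\overline\Omega$. We use the coordinates of $\mathbb C^N$ on it and denote a point and its projection by the same letter. In particular, holomorphic maps into $\widetilde\Omega$ satisfy the Cauchy estimates for bounded maps.

If $\alpha$ is a smooth closed real $1$-form on $\overline\Omega$, then $\bar\partial v=\alpha^{0,1}$ has a solution $v\in C^\infty(\overline\Omega)$ by [K1], and $\int\alpha-v$ is holomorphic. This gives a holomorphic map $\xi:\widetilde\Omega\to\mathbb C^l$, smooth up to the boundary, on which the deck group acts by integer translations. Its imaginary part is bounded.

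We write $e^{sX}$ for the flow of a holomorphic vector field $X$ on $\widetilde\Omega$. We call $X$ *admissible* if its flow is defined for all real $s$ and each deck transformation multiplies $X$ by a positive constant. Then $X=e^{b\cdot\xi}\widehat X$, with $b\in\mathbb R^l$ and $\widehat X$ single-valued on $\Omega$. Elements of $\mathfrak g$ are admissible, with $b=0$. We call an admissible field *positive* if $e^{sX}$ is defined on $\widetilde\Omega$ for $\operatorname{Im}s\ge0$.

The *exit time* of an admissible field is
$$T(q)=\sup\{\tau\ge0:\ e^{-i\tau X}q\text{ is defined}\}.$$
It satisfies $T(e^{sX}q)=T(q)+\operatorname{Im}s$. For positive $X$, Cauchy's estimates along the orbits give
$$|X^kZ|\le C_kT^{-k},\qquad k\ge1,\tag{2.1}$$
where $X^kZ$ denotes the $k$-th derivative of the coordinate map along $X$.

**Lemma 2.2.** *The function $T$ is plurisuperharmonic or identically $+\infty$, and $T\ge c\rho\,e^{-C|\xi|}$. If $X$ is positive, then $T:\widetilde\Omega\to(0,\infty]$ is continuous.*

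*Proof.* Clearly $T$ is positive and lower semicontinuous. Let $\iota$ be a closed analytic disc, and let $F$ be holomorphic with $0<\operatorname{Im}F<T\circ\iota$ on the boundary. The discs $e^{-tFX}\iota$, $0\le t\le1$, have their boundaries in a fixed compact set. Since $\widetilde\Omega$ is Stein, they stay in a compact set as long as they exist. They therefore exist up to $t=1$, so $\operatorname{Im}F<T\circ\iota$ inside. This proves the first assertion. The lower bound follows from the Hopf lemma and equivariance. For positive $X$, tautness applied to the orbits on half-planes gives upper semicontinuity. $\square$

**Proposition 2.3.** *An admissible field is smooth up to the boundary, and $\theta(X)$ is real on $M$. If $X$ is positive, then $\theta(X)\ge0$ on $M$.*

*Proof.* **Step 1.** We first show that $\theta(X)$ has a smooth boundary value. Let $F$ be holomorphic with
$$\|F\|_k:=\sup\rho^ke^{-k|\xi|}|F|<\infty.$$
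Then $F$ has a distribution boundary value. Let $g$ be smooth up to the boundary, with all derivatives $O(e^{-c|\xi|^2})$. Repeated integration by parts in $\bar Z$, as in [B2], shows that
$$\langle F,g\rangle=\lim_{\varepsilon\to0}\int_{\rho>\varepsilon}F\bar g$$
exists and is $O(\|F\|_k)$.

Take $f$ and $g$ to be holomorphic polynomials multiplied by $\exp(-\sum\xi_j^2)$, and put $U_tf=(f\circ e^{tX})\det de^{tX}$. For real $t$ a change of variables gives
$$\langle U_tf,g\rangle=\overline{\langle U_{-t}g,f\rangle}.$$
By Lemma 2.2, applied to $\pm X$, the function $U_tf$ is holomorphic in $t$ and $O(\rho^{-N})$ for $|\operatorname{Im}t|<c\rho e^{-C|\xi|}$. Hence $(U_tf-f)/t\to\operatorname{div}(fX)$ in some norm $\|\cdot\|_k$; in the same way $\|X\|_k<\infty$. We differentiate at $t=0$ and apply the divergence theorem, obtaining
$$\lim_{\varepsilon\to0}\int_{\rho=\varepsilon}f\bar g\,\operatorname{Im}\theta(X)\,\frac{dS}{|d\rho|}=0 .$$
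Sum over the deck group. The result is a distribution on $M$ which annihilates all polynomials in $Z,\bar Z$, and which is locally a positive smooth multiple of the boundary value of $\operatorname{Im}\theta(X)$. Thus the boundary value $h$ of $\theta(X)$ is real.

The wave front set of the boundary value of a holomorphic function lies in one of the two half-line bundles spanned by $\theta|_{TM}$ (see [BCT]). The same therefore holds for $h$. The wave front set of a real distribution is symmetric, so $h$ is smooth.

**Step 2.** It follows that $\theta(\widehat X)$ has a smooth boundary value. Applying a CR vector field $\bar\ell$, we see that $L(\widehat X,\ell)$ has one too. Both are of the form $\sum a_j\widehat X_j$ with smooth coefficients. We claim that for such a combination and $|\alpha|=m$,
$$\Big|\sum a_j\partial^\alpha\widehat X_j\Big|\lesssim R:=1+\rho|\nabla^m\widehat X|+\sum_{k<m}|\nabla^k\widehat X|.\tag{2.4}$$

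Choose affine coordinates with the $w$-lines transversal to $M$. Extend $a_j|_M$ and the boundary value to smooth functions $\tilde a_j$, $\tilde h$ whose $\bar w$-derivatives are flat along $M$. On each $w$-line, $\sum\tilde a_j\widehat X_j-\tilde h$ has boundary value zero and flat $\bar w$-derivative. Its extension by zero is therefore smooth in $w$, with bounds uniform in the line. Differentiating $m$ times and using $\tilde a_j=a_j+O(\rho)$ gives (2.4) for $\partial_w^m$. The operators $\partial_w^m$, for an open set of directions, span all $\partial^\alpha$ with $|\alpha|=m$. This proves (2.4). For $V=\partial^\alpha\widehat X$ we conclude that
$$|\theta(V)|\lesssim R,\qquad|L(V,V)|\lesssim R|V|.\tag{2.5}$$

**Step 3.** We use weights like those of [K1]. Fix $m$, and let
$$\omega_\varepsilon=\rho^2\Big(\frac{\rho}{\rho+\varepsilon}\Big)^k,$$
with $k$ so large that $\omega_\varepsilon e^{t|Z|^2}|\nabla^m\widehat X|$ tends to $0$ at $M$. We shall bound its maximum independently of $\varepsilon$, for a suitable large $t$. We may assume that the maximum is positive and attained at $x_y$ with $y<1/t$. Let $V$ be the largest of the vectors $\partial^\alpha\widehat X(x_y)$, $|\alpha|=m$.

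Since $\log|\nabla^m\widehat X|$ is plurisubharmonic, the second derivative test in the direction $V$ and (2.5) give
$$t|V|^2\le C\big(R^2/y^2+R|V|/y\big).$$
By maximality, $|\nabla^m\widehat X(x_{y'})|\le C|V|(y/y')^2$ for $y\le y'\le1/t$. Integration along the normal gives $R\le C_t+Cy|V|$. The constants $C$ are independent of $t$ and $\varepsilon$. For $t$ large it follows that $y|V|\le C'_t$, which bounds the maximum.

Letting $\varepsilon\to0$, we obtain $|\nabla^m\widehat X|\lesssim\rho^{-2}$ for every $m$. Hence $\widehat X$ is smooth on $\overline\Omega$. The last assertion holds because $iX$ cannot point outward when $X$ is positive. $\square$

In particular, $G_0$ acts smoothly on $\overline\Omega$. We call $x\in M$ a *double zero* of $X$ if $X(x)=0$ and $dX(x)=0$.

**Lemma 2.6.** *Let $x$ be a double zero of an admissible field $X\ne0$. In adapted coordinates the quadratic part of $X$ is*
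$$Q=cw^2\partial_w+q(z,w)\cdot\partial_z,$$
*where $c$ is real and nonzero, and $c>0$ if $X$ is positive. If no nonconstant analytic disc in $M$ passes through $x$, then $q(z,0)=0$.*

*Proof.* By tangency, the $w$-component of $Q$ is real on $\{\operatorname{Im}w=0\}$. It is therefore $cw^2$ with $c$ real, and $c\ge0$ in the positive case. As $y\to0$, the fields $y^{-2}X(yZ)$ converge to $Q$ on $\{\operatorname{Im}w>0\}$. For real $t$ their flows $y^{-1}e^{tX/y}(yZ)$ are $O(1/y)$, and by (1.4) they are defined for $|z|<c'y^{-1/2}$. So their third $z$-derivatives tend to $0$. Hence all the $Q^kz$ have degree at most two in $z$.

If there is no disc through $x$, the maps $z\mapsto e^{tX/y}(\sqrt y\,z,yw)$ converge to the constant $x$ for small $t$. The second $z$-derivatives of the rescaled flows then tend to $0$ as well, and $q(z,0)=0$.

Suppose $c=0$. For fixed $w$ the functions $Q^kz_j$ span a finite-dimensional $Q$-invariant space. So the flow of $Q$ exists for all complex times, and it preserves $w$. Let $\theta_x(v)=1$. It follows that $yT(x+iyv)\to\infty$ as $y\to0$. The line $x+\mathbb Cv$ contains a disc in $\Omega$ tangent to $M$ at $x$. After the inversion $w\mapsto-1/w$, (1.3) shows that $T=\infty$ on this disc. These discs fill an open set, so $T\equiv\infty$. The same holds for $-X$. All orbits are then entire and bounded, so $X=0$, a contradiction. $\square$

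**Lemma 2.7.** *Let $x$ be a double zero of a positive field $X\neq0$.*

(i) *For small $y$, the points $e^{i\tau X}x_y$, $\tau\ge0$, stay within $O(\sqrt y)$ of $x$.*

(ii) *If $u\ge0$ is pluriharmonic on $\widetilde\Omega$, is invariant under $e^{i\tau X}$ for $\tau\ge0$, and $u(x_y)\to0$, then $u=0$.*

*Proof.* Put $\gamma(\tau)=x_{1/(c\tau)}$ and $v=\gamma'-iX(\gamma)$. With $y=1/(c\tau)$ we have $v_z=O(y^2)$ and $v_w=O(y^3)$, so $\|v\|_y=O(\tau^{-3/2})$. By Cauchy's estimates on (1.4), the path $\tau\mapsto e^{i(\tau_1-\tau)X}\gamma(\tau)$, $\tau\le\tau_1$, has speed $O(\tau^{-3/2})$. This gives (i).

If $u>0$, Harnack's inequality on (1.4) gives
$$|(\log u\circ\gamma)'|=|d\log u(v)|=O(\tau^{-3/2}).$$
Then $u\circ\gamma$ has a positive limit, which proves (ii). $\square$

## §3 First part of the proof of Theorem 2

Let $X$ be positive, and put $J(s,q)=\det de^{sX}(q)$. For $\operatorname{Im}s\ge0$ we have $0<|J(s,q)|\lesssim\rho(q)^{-N}$. For real $t$, (1.2) gives $\rho(e^{tX}q)\ge c(q)(1+|t|)^{-2/\eta}$. Applying the upper bound to $J(-t,e^{tX}q)$, we get $|J(t,q)|\ge c(q)(1+|t|)^{-2N/\eta}$. By the Herglotz representation, the limit
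$$a(q)=-\lim_{\tau\to\infty}\tau^{-1}\log|J(i\tau,q)|\ge0$$
exists, and
$$|J(i\tau,q)|\ge c(q)\,\tau^{-C_0}e^{-a(q)\tau},\qquad\tau\ge1,\tag{3.1}$$
where $C_0$ depends only on $\Omega$. The function $a$ is invariant under $e^{i\tau X}$, and it is pluriharmonic by Harnack's inequality. We call $X$ *tame* if it is positive, nonzero, and $a$ vanishes at one point, hence everywhere.

**Lemma 3.2.** *A tame field has no zero in $\widetilde\Omega$, and its exit time is finite. A nonzero positive field with a double zero is tame.*

*Proof.* At an interior zero of a tame field we would have $|J(i\tau,q)|=1$. The maps $e^{i\tau X}$ would then be automorphisms, so all orbits would be entire and $X=0$. Finiteness of $T$ follows from (2.1). At a double zero $x$ we have $\operatorname{div}X(x)=0$, so $a(x_y)=O(\sqrt y)$ by Lemma 2.7(i). Now apply Lemma 2.7(ii) to $a$. $\square$

Let $g_j\in G$ converge to $\varphi:\Omega\to M$. Fix a small closed ball $B_0\subset\Omega$ with center $q_0$, and put
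$$\delta_j=\min_{B_0}\rho\circ g_j.$$
Corollary 1.8 gives a function $\kappa$ on $\widetilde\Omega$ such that $e^{-\kappa}\theta_\varphi$ is holomorphic and $\kappa(q_0)=0$.

**Proposition 3.3.** *Along a subsequence,*
$$\delta_j(dg_j)^{-1}\longrightarrow X\otimes e^{-\kappa}\theta_\varphi,$$
*where $X$ is tame and $\varphi$, $\kappa$ are constant on its orbits. On every compact set, $\rho\circ g_j$ is comparable to $\delta_j$.*

*Proof.* **Step 1.** The Hopf lemma, applied to $\rho^\eta\circ g_j$, gives
$$\rho\circ g_j\ge c\,\delta_j\,\rho^{1/\eta}.\tag{3.4}$$
By Cauchy's estimates for $g_j^{-1}$, the matrices $\delta_j(dg_j)^{-1}$ converge to some $\Lambda$. If $\Lambda=0$, then for any $A$ and large $j$ the inverse $g_j^{-1}$ continues over the $A\delta_j$-neighborhood of $g_j(B_0)$, with values near $B_0$. That neighborhood then lies in $\Omega$, contrary to the definition of $\delta_j$.

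If $\theta_{\varphi(q)}(v)=0$, then for any $A$ the disc $g_j(q)+\zeta v$, $|\zeta|<A\delta_j$, eventually lies in $\Omega$. So $\Lambda(q)v=0$. Hence $\Lambda=X\otimes e^{-\kappa}\theta_\varphi$, where $X\ne0$ is holomorphic on $\widetilde\Omega$ and is multiplied by positive constants under deck transformations.

Let $v_j\to v$, where $\theta_{\varphi(q)}(v)=e^{\kappa(q)}$. The curves
$$b_j(s)=g_j^{-1}\big(g_j(q)+s\delta_jv_j\big)\tag{3.5}$$
are defined on sets exhausting a half-plane $\operatorname{Im}s>-c$. By tautness they converge to a curve $b$ in $\Omega$ with $b'=\Lambda(b)v$ and $\varphi\circ b=\varphi(q)$. Along the lift of $b$ the function $e^{-\kappa}$ is holomorphic, hence constant, and so $b'=X(b)$. Thus $X$ is positive.

**Step 2.** Use adapted coordinates at $\varphi(q_0)$. Put $J_j=\det dg_j$ and $R=(\log\delta_j)^2$. In (3.5) take $q=q_0$ and $v_j=e^{i\chi(g_jq_0)}\nu$. By (1.6), $b_j$ is defined for $|s|<2R$, $\operatorname{Im}s>-c$. Comparison of $\rho^\eta\circ b_j$ with harmonic measure gives
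$$\rho(b_j(s))\gtrsim(1+|s|)^{-2/\eta},\qquad|s|\le R,\ \operatorname{Im}s\ge0.\tag{3.6}$$
We claim that for real $s$ with $|s|\le R$,
$$|J_j(b_j(s))/J_j(q_0)|\le(2+|s|)^C.\tag{3.7}$$

Write $q'=b_j(s)$, and let $B$ be the ball of radius $c\rho(q')$ about $q'$. By Lemma 1.5 and (1.6), $\rho(g_jq_0)$ and $\rho(g_jq')$ are bounded by a positive power of $\delta_j$. By (3.4), (3.6) and Lemma 1.5 again, there is $\beta'>0$ such that
$$\delta_jR^{-C}\le\rho\circ g_j\le\delta_j^{2\beta'}\quad\text{on }B.$$
After decreasing $c$, Lemma 1.7, rescaled to $B$, gives a uniformly bounded holomorphic $H$ with $\operatorname{Im}H=\chi\circ g_j+O(\delta_j^{\beta'})$. By (1.6), for large $j$ the map
$$S=g_j-s\delta_je^{H-H(q')}v_j$$
sends $B$ into $\Omega$, and $S(q')=g_j(q_0)$.

The set $g_j(B)$ contains a $w$-disc of radius $\delta_jR^{-C'}$ about $g_j(q')$. On that disc $\operatorname{Im}H\circ g_j^{-1}$ oscillates by $O(\delta_j^{\beta'})$. Hence $R\delta_j\partial_w(H\circ g_j^{-1})\to0$ at its center, and
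$$\det dS(q')=(1+o(1))J_j(q').$$
Cauchy's estimate for $g_j^{-1}\circ S$ on $B$ now gives (3.7).

**Step 3.** The harmonic function $u_j=\log|J_j(b_j)/J_j(q_0)|$ is at most $C\sqrt R$ on the half-disc of radius $R$, by (3.6) and the bound $|J_j(q_0)|\gtrsim\delta_j^N$. Seen from a fixed point $i\tau$, the circular part of the boundary has harmonic measure $O(\tau/R)$. So (3.7) gives
$$\limsup_j u_j(i\tau)\le C\log(2+\tau).$$

The field $\delta_jg_j^*v_j$ preserves the form $J_j\,dZ$. It converges to $kX$, where $k=e^{-\kappa}\theta_\varphi(\nu)$ is constant on the orbits of $X$ and equals $1$ on the orbit of $q_0$. Hence $u_j(s)\to-\log|J(s,q_0)|$. Thus $a(q_0)=0$, and $X$ is tame.

Finally, $|(dg_j)^{-1}|\lesssim1/\rho\circ g_j$, and $X$ has no zero in $\widetilde\Omega$. Therefore $\rho\circ g_j\lesssim\delta_j$ on compact sets. $\square$

**Lemma 3.8.** *The field $X$ of Proposition 3.3 has a zero on $M$.*

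*Proof.* Suppose not. Then $|X|$ is comparable to $|e^{b\cdot\xi}|$, and each derivative of $X$ is $O(|X|)$. The function $e^\kappa T$ is continuous and single-valued on $\Omega$. Along an orbit it tends to infinity with $\operatorname{Im}s$, uniformly in $\operatorname{Re}s$. Move the points $e^{ijX}q_0$ by deck transformations so that they converge to a boundary point. Their orbits then converge to a holomorphic map $f$ from $\mathbb H$ into the boundary with $f'=X(f)$. In particular,
$$|X(f(s))|\lesssim1/\operatorname{Im}s.\tag{3.9}$$

Let $x=f(t+i)$ with $t$ real. Put $X_1=X/|X(x)|$ and extend it smoothly across $M$. The function $\rho(e^{-i\tau X_1}x)$ vanishes for $\tau\le0$, so it is $O(\tau^k)$ for every $k$, uniformly in $t$. Hence
$$\rho(e^{-i\tau X_1}x_y)\ge y/2-C_k\tau^k$$
for small $y$ and $\tau$. For every $\varepsilon>0$ it follows that
$$T(x_y)\ge c_\varepsilon y^\varepsilon/|X(x)|.$$

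The image under $f$ of the hyperbolic geodesic from $t+i$ to $i$ has length $O(\log(2+|t|))$, by (3.9). Take $y=(2+|t|)^{-C}$ with $C$ large. Gronwall's inequality along this path of complex times shows that $e^{-tX}x_y$ lies within a bounded distance of $f(i)$ in the covering. By (2.1),
$$T(x_y)=T(e^{-tX}x_y)\lesssim1.$$
Choosing $\varepsilon$ small, we obtain $|X(f(t+i))|\gtrsim(2+|t|)^{-1/2}$.

The function $\operatorname{Re}(b\cdot\xi\circ f)=\log|X\circ f|+O(1)$ is harmonic, and it is $O(\log(2+|s|))$ for $\operatorname{Im}s\ge1$. The Poisson formula now gives $|X(f(i\tau))|\gtrsim\tau^{-1/2}$, which contradicts (3.9). $\square$

## §4 End of the proof of Theorem 2

In view of §3, Theorem 2 follows from the next statement.

**Proposition 4.1.** *Let $X$ be a tame field with a zero on $M$. Then $X$ has exactly one zero $p\in M$, and it is a double zero. No nonconstant analytic disc in $M$ passes through $p$, and $\Omega$ is simply connected.*

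We fix such a field. Since $X$ is holomorphic and $h=\theta(X)$ is real on $M$, we have $\operatorname{Re}dh(i\nu_x)=4\operatorname{Re}L(X,\nu_x)$. Also $h\ge0$ on $M$, and $d\rho(iX)=\operatorname{Re}h$. Taylor's formula therefore gives, at $x_y$,
$$d\rho(iX)\ge4\rho\operatorname{Re}L(X,\nu_x)-C\rho^2,\tag{4.2}$$
uniformly on bounded parts of the covering. For $q\in\widetilde\Omega$ put
$$f_q(s)=e^{(s-i)T(q)X}q,\qquad s\in\mathbb H.$$
Then $f_q(i)=q$, $\ T\circ f_q=T(q)\operatorname{Im}s$, and $|f_q'|\lesssim1/\operatorname{Im}s$.

**Lemma 4.3.** *There are constants $c,y_0>0$, uniform on $\widetilde\Omega$, such that*

(a) $\rho(f_q(s))\ge c\rho(q)\big(\operatorname{Im}s/(1+|s|^2)\big)^{1/\eta}$;

(b) $T\ge cT(q)$ *on the ball of radius $c\rho(q)$ about $q$;*

(c) $y'T(x_{y'})\ge c\,yT(x_y)$ *for $y\le y'\le y_0$.*

*Moreover, $\rho T$ is bounded on bounded parts of the covering.*

*Proof.* Statements (a)–(c) are invariant under deck transformations, so we may take $q$ in a fixed bounded part. Put $\tau=T(q)$ and $d=\min(\rho(q),1/\tau)$. By (4.2), $\rho\circ f_q\gtrsim d$ on $[i,2i]$. Then (1.2) gives (a) with $d$ in place of $\rho(q)$.

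Fix an integer $k>\max(2/\eta,2C_0)$. For $|v|\le c'd$, the curve
$$F(s)=f_q(s)+(i/s)^kv,\qquad\operatorname{Im}s>\tfrac12,$$
lies in $\widetilde\Omega$. A bounded holomorphic map of a fixed ball whose Jacobian at the center has modulus at least $\varepsilon$ covers a ball of radius $c\varepsilon^2$. Hence, by (3.1), $F(iy)$ lies in the image of $e^{i(y-1)\tau X}$ for all sufficiently large $y$. For those $y$ we have $T(F(iy))\ge(y-1)\tau$. How large $y$ must be depends on $q$, but the constant in (1.3) does not. Applying (1.3) to $T\circ F$ gives $T(q+v)\ge c\tau$. This is (b) with $d$ in place of $\rho(q)$.

Suppose $q=x_y$ and $\tau y\ge1$. Comparison with the Green function of the tangent disc at $x$ shows that $T\gtrsim\tau y/\log(2+\tau y)$ at the center of that disc. So $\tau y$ is bounded, and $d$ is comparable to $\rho(q)$. Finally, (c) follows from (b) and (1.2), applied on the tangent disc. $\square$

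Put
$$\mathcal C=\{x\in M:\ \liminf_{y\to0}yT(x_y)>0\}.$$
Here and below, local statements refer to any one branch of $X$ and $T$. By (c) and the continuity of $T$,
$$q_j\to x\in M,\quad\inf_j\rho(q_j)T(q_j)>0\ \Longrightarrow\ x\in\mathcal C.\tag{4.4}$$

**Lemma 4.5.** *Every zero of $X$ on $M$ belongs to $\overline{\mathcal C}$.*

*Proof.* **Step 1.** Suppose that $q_j=(x_j)_{y_j}\to x\notin\mathcal C$ and $\tau_j=T(q_j)\to\infty$. We claim that for every $A>0$,
$$\liminf_j\,T\big((x_j)_{(1+A)y_j}\big)/\tau_j\ge c_1,\tag{4.6}$$
where $c_1>0$ is independent of $A$ and of the sequence.

The maps $f_j=f_{q_j}$ converge to a map $\gamma:\mathbb H\to M$. Let $\kappa$ and $V$ be associated with $\gamma$ as at the end of §1, with $\kappa(i)=0$ and $V(i)=\nu_x$. By (4.4), $y_j\tau_j\to0$. Integrating (4.2) and using (1.9), we get
$$\liminf_j\rho(f_j(iy))/y_j\ge e^{\kappa(iy)},\qquad y\ge1.$$

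The functions $T_j(s,v)=T(f_j(s)+y_jv)/\tau_j$ are positive and plurisuperharmonic on sets exhausting
$$\{(s,v)\in\mathbb H\times\mathbb C^N:\ \operatorname{Im}\theta_{\gamma(s)}(v)>0\}.$$
If they tend to infinity, (4.6) is clear. Otherwise we may assume that they converge in $L^1_{\rm loc}$ to a plurisuperharmonic function $T_\infty$. By Lemma 4.3(a),(b), for each $y\ge1$,
$$T_\infty(s,v)\ge cy\quad\text{if }|s-iy|<y/2\text{ and }|v|<ce^{\kappa(iy)}.$$
By Liouville's theorem, $T_\infty(s,v)$ depends on $v$ only through $\theta_{\gamma(s)}(v)$. Hence the superharmonic function
$$u(s)=T_\infty\big(s,-AV(s)/s\big)$$
satisfies $u(iy)\ge cy$ for all large $y$. By (1.3), $u(i)\ge c_1$, and Hartogs' lemma gives (4.6).

Now let $x\notin\overline{\mathcal C}$. By (4.6), on the normals near $x$, multiplying the depth by $1+A$ leaves at least the fraction $c_1/2$ of $T$, as long as $T$ exceeds a constant depending on $A$. Iterating this with $A$ large, we find that for every $\varepsilon>0$,
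$$T=O(\rho^{-\varepsilon})\quad\text{near }x.\tag{4.7}$$

**Step 2.** Suppose that $X(x)=0$. Since $\theta(X)\ge0$ on $M$, the complex linear form $\theta_x\circ dX(x)$ vanishes on $T_xM$, and hence is zero. Extend $iX$ smoothly across $M$ and take a $C^2$ center manifold for it at $x$. The stable and unstable subspaces lie in the range of $dX(x)$, so the center manifold is transversal to $M$. It therefore contains points $q$ with $\rho(q)=y$ and $|q-x|=O(y)$.

On the center manifold the linearized flow grows at most polynomially. By variation of constants, there is $\beta\in(0,\frac12)$ such that $e^{i\tau X}q$ stays within $\sqrt y$ of $x$ for $0\le\tau\le y^{-\beta}$. By (4.2), $\rho\gtrsim y$ along this arc. At its end we have $T\ge y^{-\beta}$. So (4.7) fails, and $x\in\overline{\mathcal C}$. $\square$

**Lemma 4.8.** *Every point of $\overline{\mathcal C}$ is a double zero of $X$.*

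*Proof.* It suffices to consider $x\in\mathcal C$, and we use adapted coordinates.

**Step 1.** By (2.1) and Lemma 4.3(b), $X^kZ=O(|Z|^k)$ on an open cone with vertex $0$. So its Taylor series $A_k$, which is a formal holomorphic series, has order at least $k$. The bounded maps $e^{tX/y}(yZ)$ are defined, for small $y$, on compact subsets of the connected set
$$\{\operatorname{Im}t>0,\ \operatorname{Im}w>0\}\ \cup\ \{\operatorname{Im}t>-c,\ |Z-i\nu|<c\}.$$
Their Taylor coefficients in $t$ converge as $y\to0$, so the maps converge. By Liouville's theorem the limit is independent of $z$. Its coefficient of $t^k$ is homogeneous of degree $k$ in $Z$. Near $t=0$ the limit is therefore $\gamma(tw)$, where $\gamma$ is holomorphic and $\gamma(0)=0$. In particular,
$$X(x)=0,\qquad dX(x)=\gamma'(0)\otimes\theta_x.\tag{4.9}$$
By Lemma 4.3(a) and (4.4), $\gamma$ takes its values in $\mathcal C$ near $0$. So $X$ vanishes along $\gamma$, and $dX$ annihilates $\ker\theta$ there.

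Assume, to reach a contradiction, that $\gamma'(0)\ne0$. The formal series
$$\Phi(t,y)=\sum_{k\ge0}\frac{t^kA_k(iy\nu)}{k!\,y^k}\in\mathbb C[[t,y]]^N,\qquad A_0=Z,$$
satisfies $y\,\partial_t\Phi=A_1(\Phi)$ and $\Phi(t,0)=\gamma(it)$. Comparing coefficients of $y$ shows that $\gamma'\wedge\partial_wX(\gamma)$ has zero Taylor series. This function is holomorphic, so it vanishes. Thus the range of $dX$ along $\gamma$ is the tangent line of $\gamma$.

**Step 2.** By Corollary 1.8 we can choose holomorphic coordinates $(z_1,z'',w)$ in which $\gamma$ is the $z_1$-axis and $dw=e^{-\kappa}\theta$ along it. Then $r=O(|z''|^2+u^2)$. After a change of the variable $z_1$,
$$X=w\,\partial_{z_1}+O(|z''|^2+|w|^2).$$
In the tangency equation $\operatorname{Im}X_w=dr(X)$, where $X_w$ is the $w$-component of $X$, the right side has order three in $(z'',w)$. So the quadratic part of $X_w$ in these variables is $c(z_1)w^2$. The function $c$ is real and holomorphic, hence constant.

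Substitute $(z'',w)=y(\zeta,\omega)$. As $y\to0$, the field $X/y$ converges to a field whose $z_1$- and $\omega$-components are $\omega$ and $c\omega^2$. Let $\Gamma(a)\in M$ be the point of the axis with $z_1=a$, and put
$$\sigma(s)=\int_0^s\frac{ds'}{1-cs'}.$$
For any holomorphic $V$ with $\theta_\Gamma(V)=e^\kappa$ we obtain
$$\lim_{y\to0}e^{tX/y}\big(\Gamma(a)+y\omega V(a)\big)=\Gamma\big(a+\sigma(\omega t)\big)\tag{4.10}$$
for $(a,\omega,t)$ near $(0,i,0)$.

**Step 3.** Let $\Gamma$ be defined for $|a|<R_0$. Fix $r_0>0$ such that $\sigma$ is holomorphic and $|\sigma|<R_0$ on $\{|s|<r_0\}$. Suppose that $\Gamma$ extends to a holomorphic map of $\{|a|<R\}$ into $M$, where $R\ge R_0$. Lift it to the covering, continue $\kappa$, and choose $V$ on this disc.

By Vitali's theorem, the left side of (4.10) converges for all $|a|<R$ and $\omega,t\in\mathbb H$. The limit has values in $M$. By analytic continuation, (4.10) persists where $|\omega t|<r_0$ and $|a+\sigma(\omega t)|<R$.

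The products $\omega t$ fill $\mathbb C\setminus[0,\infty)$. Hence $\Gamma$ extends to every disc of radius $R$ with center $\sigma(s)$, where $|s|<r_0$ and $s\notin[0,\infty)$. These discs all contain $0$, so the extensions are compatible. Together they cover $\{|a|<R+r_1\}$, with $r_1>0$ independent of $R$. Thus $\Gamma$ is entire, bounded and nonconstant, which is impossible. So $\gamma'(0)=0$, and the lemma follows from (4.9). $\square$

*Proof of Proposition 4.1.* By the last two lemmas, the zero set of $X$ is the nonempty compact set $\overline{\mathcal C}$, and it consists of double zeros. Let $p$ be a point of it farthest from the origin of $\mathbb C^N$. There is a real affine function $\ell$ with $\ell(p)=0$ and $\ell>0$ on $\overline{\mathcal C}\setminus\{p\}$.

By Lemma 2.7(i), some forward orbit of $iX$ is bounded in the covering. Let $\pi$ be any limit of $e^{i\tau_jX}$, $\tau_j\to\infty$. By (2.1), $\pi$ has values in $\overline{\mathcal C}$ and is invariant under $e^{i\tau X}$. By Lemma 2.7(i), $\pi(x_y)\to x$ for every $x\in\overline{\mathcal C}$. Lemma 2.7(ii), applied to $\ell\circ\pi$ at $p$, gives $\pi\equiv p$. Hence $\mathcal C=\{p\}$.

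Lemma 2.7(i) applies at each lift of $p$, so $e^{i\tau X}$ converges to each of them. Thus $\widetilde\Omega=\Omega$. The flow carries every loop into a contractible one-sided neighborhood of $p$, so $\Omega$ is simply connected.

Finally, let $\gamma$ be an analytic disc in $M$ with $\gamma(0)=p$. Choose a holomorphic $V$ with $\theta_\gamma(V)>0$ and $V(0)=\nu_p$. For small $\zeta_0$ and $y>0$, put
$$F(s)=\gamma(\zeta)+sV(\zeta),\qquad\zeta=\zeta_0\Big(\frac{s}{s+iy}\Big)^2.$$
This maps a fixed disc $|s-ic|<c$ into $\Omega$. For fixed $y$ we have $F(iy')=p_{y'}+O(y'^2)$. By Lemma 4.3(b), $T(F(iy'))\ge c'/y'$ for all sufficiently small $y'$, with $c'$ independent of $y$. After an inversion, (1.3) gives $T(F(iy))\gtrsim1/y$. Since $\rho(F(iy))$ is comparable to $y$, (4.4) shows that $\gamma(\zeta_0/4)\in\mathcal C=\{p\}$. So $\gamma$ is constant. $\square$

Theorem 2 is now proved. For the rest of the paper, $G$ is noncompact and $\widetilde\Omega=\Omega$.

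## §5 Construction of further automorphisms

Let $X\in\mathfrak g$ be a nonzero positive field with a double zero $p$. By Lemma 3.2 and Proposition 4.1, no disc in $M$ passes through $p$. Consequently, if a sequence of automorphisms sends a relatively compact sequence of points to a sequence converging to $p$, it converges to the constant $p$.

**Lemma 5.1.** *As $t\to+\infty$, $e^{tX}\to p$.*

*Proof.* Normalize $c=1$. By Lemma 2.6,
$$X=w^2\partial_w+w(Az+bw)\cdot\partial_z+O(|Z|^3)$$
for some matrix $A$ and vector $b$. Choose $\beta\in(\frac23,1)$ which is not the real part of an eigenvalue of $A$. Put $z=|u|^\beta\zeta$, and consider the region where $u<0$, $\zeta$ is bounded and $0<\rho_0\le|u|^{3/2}$. Uniformly there, as $u\to0$,
$$\dot u=u^2(1+o(1)),\qquad\dot\rho_0=u\rho_0(2+o(1)),\qquad\dot\zeta=|u|\big((\beta-A)\zeta+o(1)\big).$$
The condition on $\rho_0$ is preserved by the flow. With $-\log|u|$ as time, the last equation is a small perturbation of a hyperbolic linear system. By Ważewski's principle [H], it has a solution with $\zeta$ bounded for all later times. The corresponding orbit lies in $\Omega$ and tends to $p$. $\square$

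**Proposition 5.2.** *The set $\{g^*X:\ g\in G_0\}$ is unbounded in $\mathfrak g$.*

*Proof.* Let $g_j\in G_0$ converge to $p$, and put $\varepsilon_j=\sqrt{\delta_j}$. After adding a multiple of $w^2$ to $w$, we may assume $r_{uu}(0)=0$. Then $\mu$ in (1.6) can be taken arbitrarily small. By Proposition 3.3, Lemma 1.7 and a diagonal argument, there are holomorphic functions $H_j\to0$, on domains exhausting $\Omega$, with
$$\operatorname{Im}H_j=\chi\circ g_j+o(\varepsilon_j).$$
For real $s$ define
$$S_j^s=g_j+s\varepsilon_je^{H_j}\nu.$$
Uniformly for bounded $s$ and on compact subsets of $\Omega$,
$$\rho_0\circ S_j^s=\rho_0\circ g_j+o(\delta_j),\qquad\det dS_j^s=(1+o(1))\det dg_j.\tag{5.3}$$
The first relation follows from (1.6). For the second, $\operatorname{Im}H_j\circ g_j^{-1}$ oscillates by $o(\varepsilon_j)$ on $w$-discs of radius $c\delta_j$. Hence $\varepsilon_j\partial_w(H_j\circ g_j^{-1})\to0$.

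**Step 1.** Suppose that $s_j$ is bounded and $S_j^{s_j}(q_0)=h_j(q_j)$, where $h_j\in G$ and $q_j$ converges in $\Omega$. We claim that $F_j=h_j^{-1}\circ S_j^{s_j}$ converges, along a subsequence, to an automorphism.

We have $h_j\to p$, and $\rho\circ h_j$ is comparable to $\delta_j$ on compact sets. So the construction above, applied to $h_j$, gives functions $H_j'$. Since $r_{uu}(0)=0$, we have $\chi(h_jq_j)-\chi(g_jq_0)=o(\varepsilon_j)$. By adding constants we may therefore arrange that $H_j'(q_j)=H_j(q_0)$. Then
$$F_j'=g_j^{-1}\circ\big(h_j-s_j\varepsilon_je^{H_j'}\nu\big)$$
sends $q_j$ to $q_0$. By tautness, $F_j$ and $F_j'$ converge to self-maps $F$ and $F'$ of $\Omega$. By (5.3), each of $F'\circ F$ and $F\circ F'$ has a fixed point with Jacobian $1$. Both are automorphisms, so $F\in G$.

**Step 2.** By properness, there is a ball $U\Subset\Omega$ about $q_0$ with $Gq_0\cap\overline U\subset G_0q_0$, and $G_0\overline U$ is closed in $\Omega$. Fix $s$. We claim that $S_j^s(q_0)\in G_0U$ for large $j$.

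Otherwise, let $s_j$ be the first parameter between $0$ and $s$ at which $S_j^{s_j}(q_0)$ leaves $G_0U$. Then $S_j^{s_j}(q_0)=h_j(q_j)$ with $h_j\in G_0$ and $q_j\in\overline U\setminus G_0U$. Step 1 yields $F\in G$ with $F(q_0)\in\overline U\setminus G_0U$, contrary to the choice of $U$.

Thus $S_j^s=h_j\circ F_j$ with $h_j\in G_0$, where $F_j$ converges to an element of the compact set $\{F\in G:F(q_0)\in\overline U\}$. This set does not depend on $s$.

**Step 3.** Suppose the proposition is false. Then the fields $(S_j^s)^*X=F_j^*h_j^*X$ are bounded in $C^1(U)$ for large $j$, by a constant independent of $s$. Put
$$\psi=d\rho_0(iX)=c\operatorname{Re}w^2+O(|Z|^3).$$
The function $\psi\circ S_j^s$ is the derivative of $\rho_0\circ S_j^s$ along $i(S_j^s)^*X$. Let $\phi\in C_0^\infty(U)$ have integral $1$. Integration by parts and (5.3) give
$$\limsup_j\ \delta_j^{-1}\Big|\int\phi\cdot(\psi\circ S_j^s)\Big|\le C,$$
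with $C$ independent of $s$. On the other hand, Taylor's formula gives
$$\psi\circ S_j^s+\psi\circ S_j^{-s}-2\psi\circ S_j^0=(2cs^2+o(1))\,\delta_j.$$
Since $c>0$, this is a contradiction for large $s$. $\square$

## §6 Proof of Theorem 1

By Lemma 2.6, the elements of $\mathfrak g$ with a double zero at a given point form a space of dimension at most one. Let $\Sigma\subset M$ be the set of points at which this space contains a nonzero positive field. For $x\in\Sigma$, let $X_x$ be that field, normalized by $c=1$.

The set $\Sigma$ is nonempty by §§3–4, and it is $G_0$-invariant. Positivity is a closed condition by tautness, so $\Sigma$ is compact and $X_x$ depends continuously on $x$. For $g\in G_0$ define $\lambda(g,x)>0$ by $g^*\theta_{gx}=\lambda(g,x)\theta_x$. Then
$$g_*X_x=X_{gx}/\lambda(g,x).$$
Fix $p\in\Sigma$ and put $X=X_p$.

**Lemma 6.1.** *There are $B\in\mathfrak g\setminus\{0\}$ and $k>0$ such that $[B,[B,X]]=kB$.*

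*Proof.* By Proposition 5.2, for each $x\in\Sigma$ there is $a\in G_0$ with $\lambda(a,x)<\frac12$. By compactness, finitely many such $a$ suffice. Choose $a_j$ among them inductively so that
$$x_0=p,\qquad\lambda(a_j,x_{j-1})<\tfrac12,\qquad x_j=a_jx_{j-1}.$$
Put $g_j=a_j\cdots a_1$, $\ \lambda_j=\lambda(g_j,p)\le2^{-j}$, and $p_j=(x_j)_{y\lambda_j}$, with $y$ small.

By Taylor's formula, $a_jp_{j-1}-p_j$ is the sum of a complex tangent vector of size $O(y\lambda_j)$ and an error $O(y^2\lambda_j^2)$. Hence
$$\|a_jp_{j-1}-p_j\|_{y\lambda_j}\lesssim\sqrt{y\lambda_j}.$$
Apply Lemma 1.5 to $g_j^{-1}$ on the sets (1.4). This gives
$$\big|\rho^{1/3}(g_j^{-1}p_j)-\rho^{1/3}(g_{j-1}^{-1}p_{j-1})\big|\lesssim\sqrt{y\lambda_j}.$$
The sum of these errors is $O(\sqrt y)$, while the initial value of $\rho^{1/3}$ is comparable to $y^{1/3}$. So for a fixed small $y$, the points $g_j^{-1}p_j$ stay in a compact subset of $\Omega$.

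Let $x_j\to x\in\Sigma$ along a subsequence. Then $g_j\to x$. By Proposition 3.3 we may assume that $\delta_j/\lambda_j\to k/2>0$ and that $\delta_j(dg_j)^{-1}\to B\otimes\theta_x$ with $B\ne0$. In adapted coordinates at $x$, put $B_j=\delta_jg_j^*\partial_w$. Since $X=g_j^*X_{x_j}/\lambda_j$, we have
$$[B_j,[B_j,X]]=\frac{\delta_j}{\lambda_j}\,\delta_j(dg_j)^{-1}\big(\partial_w^2X_{x_j}\circ g_j\big)\longrightarrow kB.\qquad\square$$

**Lemma 6.2.** *There are $E,Y\in\mathfrak g$ such that $Y$ is positive, $E(p)=0$, $\theta_p(Y)=1$, and*
$$[E,X]=X,\qquad[E,Y]=-Y,\qquad[Y,X]=2E.$$

*Proof.* Let $v=B(p)$. Evaluating Lemma 6.1 at $p$ gives $2Q(v)=kv$. If $\theta_p(v)=0$, then $Q(v)=0$ by Lemma 2.6, so $v=0$. In that case $[B,X]$ has a double zero at $p$ and is a multiple of $X$. Then $B$ is a multiple of $X$, and $[B,[B,X]]=0$, a contradiction. Hence $\theta_p(v)\ne0$.

Put $E=[B,X]/(2\theta_p(v))$. It vanishes at $p$, and the linear part of its $w$-component is $w$. So $[E,X]$ has a double zero at $p$ with $c=1$, and therefore equals $X$.

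Morozov's lemma [J, Ch. III, §11] states that, in a finite-dimensional Lie algebra of characteristic zero, a pair with $[E,X]=X$ and $E\in[\mathfrak g,X]$ can be completed to a triple with the stated relations. The last relation gives $\theta_p(Y)=1$. The Weyl element $\exp\frac\pi2(X+Y)$ carries $X$ to $Y$, so $Y$ is positive. $\square$

*Proof of Theorem 1.* **Step 1.** For $\operatorname{Im}s\ge0$, the map $e^{sY}$ is a smooth embedding of $\overline\Omega$ in itself, and
$$(e^{sY})^*E=E+sY,\qquad(e^{sY})^*X=X+2sE+s^2Y.$$
Put $o=e^{iY}p\in\Omega$, and
$$E'=E-iY,\qquad X'=X-2iE-Y,\qquad K=X+Y=2iE'+X'.$$
At $o$, the field $E'$ vanishes and $X'$ vanishes to second order. Also $[E',X']=X'$. Hence, as germs at $o$,
$$K=2i\,(e^{iX'/2})^*E'.\tag{6.3}$$
The flow of $K$ lies in the compact isotropy group of $o$. So $K$ can be linearized and diagonalized at $o$, with imaginary eigenvalues. By (6.3) the same holds for $E'$, with real eigenvalues.

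We have $e^{tE}o=e^{ie^tY}p\to p$ as $t\to-\infty$. Hence $e^{tE}\to p$, and
$$e^{tE'}=e^{i(1-e^t)Y}\circ e^{tE}\longrightarrow o\quad\text{on }\Omega\cup\{p\}.$$
Thus all eigenvalues of $E'$ at $o$ are positive.

**Step 2.** The vector $Y(o)\neq0$ is an eigenvector with eigenvalue $1$. Take a complementary invariant hyperplane in linearizing coordinates and move it by the flow of $Y$. This gives a chart $\Psi=(z,w)$ at $o$ with $\Psi(o)=(0,i)$, in which
$$Y=\partial_w,\qquad E=w\partial_w+\sum a_kz_k\partial_{z_k},\qquad a_k>0.$$
By means of the injective maps $e^{tE'}$, $t\le0$, the chart extends to a smooth embedding of their basin of attraction in $\overline\Omega$. The basin contains $\Omega$ and a neighborhood of $p$, and $\Psi(p)=0$.

Near $0$, the image of $\Omega$ is $\{\operatorname{Im}w>\psi(z)\}$ with $\psi$ smooth. Put $A=\operatorname{diag}(a_k)$. Invariance under $E$ gives $\psi(e^{tA}z)=e^t\psi(z)$ for $t\le0$. By Taylor's formula, $\psi$ is a polynomial whose monomials $z^\alpha\bar z^\beta$ satisfy $a\cdot\alpha+a\cdot\beta=1$. Applying the flow of $E$ again, we find
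$$\Psi(\Omega)=\{\operatorname{Im}w>\psi(z)\}.$$

**Step 3.** The germ $e^{2\pi iE'}$ preserves $X'$. By (6.3) it therefore coincides with the automorphism $e^{\pi K}$. In our coordinates it is the map $(z,w)\mapsto(e^{2\pi iA}z,w)$. Hence $a\cdot\alpha-a\cdot\beta$ is an integer for every monomial of $\psi$. Such a monomial is either pluriharmonic or satisfies $a\cdot\alpha=a\cdot\beta=\frac12$. Subtracting a holomorphic polynomial in $z$ from $w$, we replace $\psi$ by a polynomial $P$ with
$$P(e^{sA}z)=e^{\operatorname{Re}s}P(z),\qquad s\in\mathbb C.$$

If $P(z)\le0$ for some $z\ne0$, then $s\mapsto(e^{sA}z,i)$ would give a nonconstant entire curve in $\Omega$. So $P>0$ off the origin. Restricting $P$ to the coordinate axes gives $a_k=1/(2m_k)$ with $m_k$ a positive integer. Thus $P$ is balanced. The substitution
$$w=i\,\frac{1-w'}{1+w'},\qquad z_k=z_k'\,(1+w')^{-1/m_k}$$
identifies $\{\operatorname{Im}w>P(z)\}$ with the ellipsoid (0.1).

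The ellipsoid is bounded and pseudoconvex, and its boundary is smooth and real analytic. It is therefore of finite type, and its Bergman projection preserves smoothness up to the boundary [DF2], [K2]. By Bell's theorem [B1], a biholomorphism between smoothly bounded pseudoconvex domains, one of which has the latter property, extends to a diffeomorphism of the closures. The converse implication in Theorem 1 was noted in §0. This proves Theorem 1. Corollary 1.1 follows, since finite type is invariant under CR diffeomorphisms. $\square$

## §7 Examples

The following domains, whose boundaries are not everywhere smooth, illustrate the two difficulties addressed in §§3–4.

**Example 7.1.** Let $\psi\ge1$ be a bounded smooth subharmonic function on the unit disc, and let
$$D=\{|z|<1,\ \operatorname{Im}w>|w|^2\psi(z)\}.$$
This domain is bounded and pseudoconvex. Its automorphisms $(z,w)\mapsto(z,w/(1-tw))$, $t\in\mathbb R$, converge to $(z,0)$ as $t\to\infty$. The boundary is smooth near each point of the open limit disc. Hence such discs cannot be excluded by an argument that is local on the disc. In §4 we reach the edge through the extreme point of $\overline{\mathcal C}$.

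**Example 7.2.** Let
$$D=\{1<|z|<2,\ \operatorname{Im}(we^{-i\log|z|^2})>0\},$$
and let $g_j(z,w)=(z,w/j)$. The construction of §3 gives a positive multiple of $z^{2i}\partial_w$. This field is multiplied by $e^{-4\pi}$ when $z$ goes once around the annulus, so it exists only on a covering of $D$.
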